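\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\fin}{\hfill\vrule height4pt width3pt depth2pt\medskip}
\newcommand{\pf}{\noindent{\em Proof}. }
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\rt}{rt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\depth}{depth}

\newtheorem{itheorem}{Theorem}
\newtheorem{icorollary}[itheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Uniform bounds independent of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

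\section{Introduction}

Let $(A,\m,k)$ be a noetherian local ring, $M$ a Cohen--Macaulay $A$-module of dimension $d\geq 1$, and $I$ a proper ideal such that the length $\lambda(M/IM)$ is finite. Write $\R(I;M)=\oplus_{n\geq 0}I^nMt^n$ for the {\em Rees module} and $\G(I;M)=\oplus_{n\geq 0}I^nM/I^{n+1}M$ for the {\em associated graded module}. We omit $M$ when $M=A$, so that $\G(\m)$ is the {\em tangent cone} of $A$. The {\em relation type} $\rt(I;M)$ is the least $r\geq 1$ such that the kernel of ${\rm Sym}(I)\otimes M\to\R(I;M)$ is generated in degrees at most $r$. Castelnuovo--Mumford regularity is denoted by $\reg$.

The Hilbert series of $\G(I;M)$ is $h(z)/(1-z)^d$, where $h(z)=\sum h_iz^i$ is a polynomial with $h_0=\lambda(M/IM)$. The {\em multiplicity} is $e_0=h(1)$ and the first Hilbert coefficient is $e_1=h'(1)$. We shall also use the non-negative integers
$$\varepsilon(I;M)=e_0-h_0-h_1,\qquad s(I;M)=e_1-e_0+\lambda(M/IM).$$
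For $I=\m$ and $M=A$, they measure the distance from equality in Abhyankar's inequality $e_0\geq h_1+1$ and in Northcott's inequality $e_1\geq e_0-1$. Here $h_1$ is the embedding codimension.

Planas-Vilanova \cite{P1} proved that the maximal ideals of an excellent ring have bounded relation type with respect to a given module. From this he recovered the uniform Artin--Rees theorem of Duncan and O'Carroll \cite{DO}. His bound comes from a stratification of the spectrum, and one would like to know which numerical data really control it. In the Cohen--Macaulay case, Srinivas and Trivedi \cite{ST,Tr} showed that the multiplicity {\em and the dimension} suffice, and that they leave only finitely many possible Hilbert functions. The bounds of Rossi, Trung and Valla \cite{RTV} and of Linh \cite{Li} are of the order $e_0^{3(d-1)!}$. Our main result removes the dimension. For integrally closed ideals it removes the multiplicity as well.

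\begin{itheorem}\label{A}
For every $n\geq 0$ there is an integer $N(n)$ with the following property. Let $A$, $M$, $I$ be as above, of any dimension and characteristic, and assume one of the following:
\begin{itemize}
\item[$(a)$] $\varepsilon(I;M)\leq n$ and $s(I;M)\leq n$.
\item[$(b)$] $e_0(I;M)\leq n$.
\item[$(c)$] $M=A$, $I$ is integrally closed (for instance $I=\m$), and $s(I)\leq n$.
\end{itemize}
Then $\rt(I;M)$, $\reg\G(I;M)$, $d-\depth\G(I;M)$ and $\sum_{i\geq 2}i|h_i|$ are all at most $N(n)$.
\end{itheorem}

Statements of this kind were known for the first few values of the invariants. See Huneke \cite{Hu} and Ooishi \cite{Oo} for $s=0$, Sally \cite{Sa2} and Goto, Nishida and Ozeki \cite{GNO} for $s=1$, and the monograph \cite{RV3}. Our proof uses the solution of Stillman's conjecture by Ananyan and Hochster \cite{AH}. Conversely, Theorem \ref{A} for tangent cones implies Stillman's conjecture (Proposition \ref{stillman}). It is therefore a common generalization of the theorems of Ananyan--Hochster and Srinivas--Trivedi.

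\begin{icorollary}\label{B}
Let $e\geq 1$.
\begin{itemize}
\item[$(i)$] The tangent cones of all Cohen--Macaulay local rings of multiplicity $e$ have only finitely many graded Betti tables.
\item[$(ii)$] There is an integer $r$, depending only on $e$, with the following property. Let $A$ be any noetherian ring, $N\subseteq M$ finitely generated $A$-modules and $I$ an ideal primary to a maximal ideal $\m$. If $(M/N)_\m$ is Cohen--Macaulay, of multiplicity at most $e$ with respect to $I$, then $I^nM\cap N=I^{n-r}(I^rM\cap N)$ for all $n\geq r$.
\end{itemize}
\end{icorollary}

Unlike the results of \cite{DO,P1}, and the uniform Artin--Rees theorem for all ideals in \cite{MMRS}, part $(ii)$ needs a Cohen--Macaulay hypothesis. In exchange it needs no excellence, and one exponent serves for all rings.

For the reduction number there is a precise expected bound. A {\em reduction} of $I$ with respect to $M$ is an ideal $J\subseteq I$ with $I^{r+1}M=JI^rM$ for some $r$, and the least such $r$ is denoted by $r_J(I;M)$. Rossi \cite{Ro} proved that $r_J(I)\leq s(I)+1$ for minimal reductions in dimension at most two. Whether this holds in higher dimension is a well-known problem, often called Rossi's conjecture (see \cite{Ro,RV3}). As far as we know, it had been verified only under additional hypotheses, such as $\depth\G(I)\geq d-2$ or $s(I)$ small. Our second theorem proves it in characteristic zero.

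\begin{itheorem}\label{C}
Assume that $A$ contains a field whose characteristic is zero or greater than $s(I;M)$. Then every reduction $J$ generated by $d$ elements satisfies
$$r_J(I;M)\leq e_1-e_0+\lambda(M/IM)+1.$$
\end{itheorem}

We do not know whether this exact bound holds in small positive characteristic or in mixed characteristic.

Finally, we ask whether $\varepsilon$ alone could be used in Theorem \ref{A}. The tangent cone of a Cohen--Macaulay ring is Cohen--Macaulay if $\varepsilon=0$ \cite{Sa1}. It has depth at least $d-1$ if $\varepsilon=1$; this is Sally's conjecture, proved by Rossi and Valla \cite{RV1} and by Wang \cite{Wa}. These results led to the question of whether $\varepsilon=2$ forces depth at least $d-2$ (see \cite{RV2,RV3}). In fact it forces no positive depth at all.

\begin{itheorem}\label{D}
For every $d\geq 2$ there is a Cohen--Macaulay local ring of dimension $d$ and embedding dimension $e_0+d-3$ whose tangent cone has depth zero.
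\end{itheorem}

There are also $\m$-primary ideals with $s=1$ and $d-\depth\G(I)$ arbitrarily large \cite{GNO}. So neither inequality can be dropped from condition $(a)$.

\section{Sally modules}

In Sections 2, 3 and 4 we keep $A$, $M$, $I$ as in the Introduction, and abbreviate $\varepsilon=\varepsilon(I;M)$ and $s=s(I;M)$. Let $J=(x_1,\ldots,x_d)$ be a reduction of $I$ with respect to $M$. One exists if $k$ is infinite.

Let $B=A[T_1,\ldots,T_d]$ be a polynomial ring, acting on $M[t]$ through $T_i\mapsto x_it$. We write $T$ for the sequence of variables, $k[T]=B/\m B$, and $H_i(T;-)$ for Koszul homology. Since $x_1,\ldots,x_d$ is an $M$-regular sequence,
\begin{equation}\label{quasi}
\G(J;M)\simeq (M/JM)[T]\quad\mbox{and}\quad\lambda(M/JM)=e_0.
\end{equation}
Put $L_0=M$ and $L_n=J^{n-1}IM$ for $n\geq 1$. Consider the graded $B$-modules
$$L=\oplus_{n\geq 0}L_nt^n\ \subseteq\ E=\R(I;M),\qquad S=E/L\ \subseteq\ \cP=M[t]/L.$$
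Up to a shift, $S$ is the {\em Sally module} of Vasconcelos \cite{V1}. It is finitely generated, and
$$S/TS=\oplus_{n\geq 2}I^nM/JI^{n-1}M.$$
The results of this section are essentially known (see \cite{V1,RV3}). We prove them in the form that we need.

\begin{lemma}\label{chain}
$\cP$ is the union of a chain of graded submodules $0=\cP_0\subset\cP_1\subset\cdots$ with $\cP_i/\cP_{i-1}\simeq k[T](-n_i)$ and $n_i\geq 1$.
\end{lemma}

\pf Choose a composition series $JM=M_0\subset\cdots\subset M_{e_0}=M$ that passes through $IM$. For $j\geq 1$, let $C^{j,i}\subseteq M[t]$ have component $J^{n-j}M_i$ in degree $n\geq j$, and component $M$ in lower degrees. Then $C^{j,e_0}=C^{j+1,0}$, and $C^{j,i}/C^{j,i-1}\simeq k[T](-j)$ by (\ref{quasi}). These submodules exhaust $M[t]$, and $L$ is one of the $C^{1,i}$. \fin

Fix such a chain. For a $B$-submodule $N$ of $\cP$, let $\fa_i(N)\subseteq k[T]$ be the image of $N\cap\cP_i$ in $\cP_i/\cP_{i-1}$. We call the nonzero ideals $\fa_i(N)$ the {\em layers} of $N$.

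Put $G=\G(I;M)$, $G^0=\oplus L_n/L_{n+1}$ and $W=\oplus I^nM/L_{n+1}$. There are exact sequences of graded $B$-modules
\begin{gather}
0\to (M/IM)[T]\to G^0\to (IM/JM)[T](-1)\to 0,\label{seq1}\\
0\to G^0\to W\to S\to 0,\qquad 0\to S(1)\to W\to G\to 0.\label{seq2}
\end{gather}
The first one comes from (\ref{quasi}) and the inclusions $L_{n+1}\subseteq J^nM\subseteq L_n$.

\begin{lemma}\label{numbers}
The module $S$ has exactly $s$ layers, $\lambda(I^2M/JIM)=\varepsilon$, and $\lambda((S/TS)_n)\leq\varepsilon^{n-1}$ for all $n\geq 2$.
\end{lemma}

\pf Write the Hilbert series of $S$ as $z^2p(z)/(1-z)^d$. Then $p(0)=\lambda(I^2M/JIM)$. A nonzero ideal has rank one, so $p(1)$ is the number of layers. By (\ref{seq1}) and (\ref{seq2}),
\begin{equation}\label{hpoly}
h(z)=\lambda(M/IM)+\lambda(IM/JM)z+z(z-1)p(z).
\end{equation}
Hence $p(0)=\varepsilon$ and $p(1)=s$.

Now choose $y_1,\ldots,y_\varepsilon\in I$ with $I^2M=JIM+\sum y_iIM$. Multiplying this equality by $I^{n-1}$ shows that $(S/TS)_{n+1}=\sum y_i(S/TS)_n$ for $n\geq 2$. The last assertion follows. \fin

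Note that $S$ is not in general a module over $\R(I)$, because $L$ need not be stable under $It$. The next section gives two ways around this difficulty.

\section{Reduction numbers}

The first way is to construct a substitute for the missing action. To it we apply the Cayley--Hamilton argument that Vasconcelos \cite{V2} used for graded algebras.

\begin{theorem}\label{rossi}
Assume that $A$ contains a field. Then $y^sI^2M\subseteq JI^{s+1}M$ for every $y\in I$. If $s!$ is invertible in $A$, then $r_J(I;M)\leq s+1$.
\end{theorem}

\pf We may assume that $A$ is complete and contains $k$ as a coefficient field. Then $k[T]$ is a subring of $B$. By Lemma \ref{numbers}, $S$ is a finitely generated torsion-free $k[T]$-module of rank $s$.

Choose $k$-subspaces $V_0$, $V_1$ with $M=V_0\oplus IM$ and $IM=V_1\oplus JM$, and put
$$\Phi_n=\sum_{|\alpha|<n}x^\alpha V_0+\sum_{|\alpha|<n-1}x^\alpha V_1.$$
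By (\ref{quasi}), $M=\Phi_n\oplus L_n$ for every $n$. Clearly $x_i\Phi_n\subseteq\Phi_{n+1}$. So $\oplus\Phi_nt^n$ is a complement of $L$ in $M[t]$ as a graded $k[T]$-module. Its intersection with $E$ is a complement of $L$ in $E$. Hence the projection $\pi:E\to S$ has a graded $k[T]$-linear section $\sigma$.

Given $y\in I$, define $\theta(\xi)=\pi(yt\cdot\sigma(\xi))$. This is a $k[T]$-linear endomorphism of $S$ of degree one. The map that it induces on $S/TS=\oplus_{n\geq 2}I^nM/JI^{n-1}M$ is multiplication by $y$.

Since $S$ is finitely generated, the eigenvalues of $\theta$ on the $s$-dimensional space $S\otimes_{k[T]}k(T)$ are integral over $k[T]$. As $k[T]$ is normal, the characteristic polynomial has its coefficients $c_i$ in $k[T]$. As $S$ is torsion-free,
$$\theta^s+c_1\theta^{s-1}+\cdots+c_s=0\quad\mbox{on }S.$$
Taking the component of degree $s$ of this identity, we may assume that $c_i$ is a form of degree $i$. Thus $\theta^s(S)\subseteq TS$, and so $y^sI^2M\subseteq JI^{s+1}M$.

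If $s!$ is invertible, the identity
$$s!\,y_1\cdots y_s=\sum_{U\subseteq\{1,\ldots,s\}}(-1)^{s-|U|}\Big(\sum_{i\in U}y_i\Big)^s$$
shows that $I^s$ is generated by $s$-th powers. Hence $I^{s+2}M=JI^{s+1}M$. \fin

This proves Theorem \ref{C}. The second way works in every characteristic, but it counts generators instead of rank. It is an abstract form of the determinant trick of \cite{RV1,Wa,Ro}.

\begin{lemma}\label{det}
Let $B'\to C$ be a homomorphism of commutative rings, $Z$ a subset of $C$, $X$ a $C$-module and $Y$ a $B'$-submodule of $X$. Let $Y^{(j)}$ be the sum of the submodules $z_1\cdots z_iY$ with $0\leq i\leq j$ and $z_1,\ldots,z_i\in Z$. If $X/Y$ is generated over $B'$ by $\nu$ elements, then $Y^{(j)}=Y^{(\nu)}$ for all $j\geq\nu$.
\end{lemma}

\pf We may assume $\nu\geq 1$. Let $q_1,\ldots,q_\nu$ generate $X$ modulo $Y$, and take $z_0,\ldots,z_\nu\in Z$. For $i=1,\ldots,\nu$ choose $b_{ij}\in B'$ with $z_iq_i-\sum_jb_{ij}q_j\in Y$. Put
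$$\Delta=\det\big({\rm diag}(z_1,\ldots,z_\nu)-(b_{ij})\big).$$
By Cramer's rule, $\Delta q_j\in Y^{(\nu-1)}$. Also $\Delta Y\subseteq Y^{(\nu)}$, so $\Delta X\subseteq Y^{(\nu)}$. In particular, $\Delta z_0Y\subseteq Y^{(\nu)}$. Now $\Delta-z_1\cdots z_\nu$ is a $B'$-linear combination of products of fewer than $\nu$ elements of $Z$. Therefore $z_0z_1\cdots z_\nu Y\subseteq Y^{(\nu)}$, that is, $Y^{(\nu)}$ is stable under $Z$. \fin

We shall use this with $Y=L$ and $Z=It$. Then $L^{(j)}$ is the $B$-submodule of $E$ generated by the elements of degree at most $j+1$, and $E=\bigcup_jL^{(j)}$. As a first application, we compare the hypotheses of Theorem \ref{A}.

\begin{lemma}\label{compare}
One has $\varepsilon\leq e_0^2$ and $s\leq e_0^2$. If $M=A$ and $I$ is integrally closed, then $\varepsilon\leq s$.
\end{lemma}

\pf Choose $y_1,\ldots,y_{e_0}\in I$ with $IM=JM+\sum y_iM$. They define a surjection $(IM/JM)^{e_0}\to I^2M/JIM$. Hence $\varepsilon\leq e_0^2$.

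Localize at $\p=\m B$. By Lemma \ref{numbers}, $\lambda(S_\p)=s$. The element $T_1$ becomes a unit, and $x_iT_1=x_1T_i$ on $M[t]$. So (\ref{quasi}) gives $\lambda(X/x_1X)=e_0$ for $X=\R(J;M)_\p$. Since $x_1$ is regular on $E$, and $E_\p/\R(J;M)_\p$ has finite length, the same equality holds for every $X$ between $\R(J;M)_\p$ and $E_\p$. In particular, $E_\p$ is generated by $e_0$ elements, and $E_\p=L^{(e_0)}_\p$ by Lemma \ref{det}. Since $x_1L^{(j+1)}\subseteq L^{(j)}$, each $L^{(j+1)}_\p/L^{(j)}_\p$ has length at most $e_0$. Hence $s\leq e_0^2$.

If $M=A$ and $I$ is integrally closed, then $I^2\cap J=JI$. This follows from the theorem of Huneke and Itoh \cite{Hu,It} that $J\cap\overline{J^2}=J\overline{J}$ when $J$ is generated by a regular sequence. So $(I^2+J)/J$ has length $\varepsilon$. By (\ref{quasi}), the submodule $\oplus_{n\geq 2}J^{n-2}I^2/J^{n-1}I$ of $S$ maps onto $((I^2+J)/J)[T](-2)$. Comparing lengths at $\p$ gives $\varepsilon\leq s$. \fin

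\section{Uniform bounds}

We use the theorem of Ananyan and Hochster \cite{AH} (see also \cite{ESS}) in the following form.

\begin{theorem}\label{AH}
{\rm \cite{AH}} Let $\fa$ be an ideal of a polynomial ring over a field, generated by at most $n$ forms of degree at most $n$. Then the sum of the Betti numbers of $\fa$, and the degrees occurring in its minimal graded free resolution, are bounded in terms of $n$ alone.
\end{theorem}

From now on, {\em bounded} means bounded above by a function of $n$ alone.

\begin{lemma}\label{koszul}
Let $N$ be a graded submodule of $\cP$ with at most $n$ layers. Suppose that $N/TN$ has length at most $n$ and vanishes in degrees greater than $n$. Then $\oplus_iH_i(T;N)$ has bounded length and is concentrated in bounded degrees. Moreover, every layer of $N$ is generated in bounded degrees.
\end{lemma}

\pf We use induction on the number of layers, the case $N=0$ being trivial. Let $\fa=\fa_i(N)$ be the last layer and put $N'=N\cap\cP_{i-1}$. There is an exact sequence
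$$0\to N'\to N\to\fa(-n_i)\to 0.$$
It shows that $n_i\leq n$ and that $\fa$ is generated by at most $n$ forms of degree at most $n$. By Theorem \ref{AH}, the total Koszul homology of $\fa(-n_i)$ has bounded length and degrees. The exact sequence
$$H_1(T;\fa(-n_i))\to N'/TN'\to N/TN$$
then bounds the length and the degrees of $N'/TN'$. So the inductive hypothesis applies to $N'$, with $n$ replaced by a larger bounded integer. The long exact sequence of Koszul homology finishes the proof. \fin

In view of Lemma \ref{numbers}, what remains is to bound the degrees of the generators of $S$. We do this first in codimension one. We then apply Lemma \ref{det} to the largest module that agrees with $E$ in codimension one.

\begin{proposition}\label{sally}
Assume that $k$ is infinite, $\varepsilon\leq n$ and $s\leq n$. Then $\oplus_iH_i(T;S)$ has bounded length and is concentrated in bounded degrees.
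\end{proposition}

\pf Let $N=L^{(s)}/L$, the submodule of $S$ generated in degrees at most $s+1$. Then $N/TN=(S/TS)_{\leq s+1}$ has bounded length by Lemma \ref{numbers}. By Lemma \ref{koszul}, the layers of $N$ are generated in bounded degrees.

Let $\Sigma$ be the set of primes $\p\supseteq\m B$ of $B$ such that $\p/\m B$ has height at most one. For $\p\in\Sigma$, the ring $k[T]_\p$ is a field or a discrete valuation ring. So every layer of $S$ becomes principal at $\p$, and $S_\p$ is generated by $s$ elements. Lemma \ref{det}, applied to $L_\p\subseteq E_\p$, gives $N_\p=S_\p$. Define
$$E'=\{\xi\in M[t]\mid \xi/1\in E_\p\mbox{ for all }\p\in\Sigma\},\qquad S'=E'/L.$$
Since $E$ is an $\R(I)$-submodule of $M[t]$, so is $E'$. Moreover $N\subseteq S\subseteq S'$, and these three modules agree at every $\p\in\Sigma$. We are going to bound the number of generators of $S'$.

The ideals $\fa_i(N)\subseteq\fa_i(S')$ agree at all primes of $k[T]$ of height at most one. In particular, they are nonzero for the same indices $i$, of which there are $s$. For such an index write $\fa_i(N)=\gamma_i\fb_i$, where $\gamma_i$ is the greatest common divisor of the elements of $\fa_i(N)$. Then $\fa_i(S')\subseteq(\gamma_i)$, and therefore
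\begin{equation}\label{conductor}
\fb_i\,\fa_i(S')\subseteq\fa_i(N).
\end{equation}
The ideal $\fb_i$ is generated in bounded degrees. It is either the unit ideal or of height at least two. Choose a nonzero form $f_i\in\fb_i$ of bounded degree for each $i$. Since $k$ is infinite, we can then choose nonzero forms $g_i\in\fb_i$ of bounded degree that are coprime to $\prod_jf_j$. Lift all these forms to forms in $B$, and put $f=\prod f_i$ and $g=\prod g_i$.

By (\ref{conductor}), $f_i(S'\cap\cP_i)\subseteq N+(S'\cap\cP_{i-1})$. Descending through the layers, we get $fS'\subseteq N$. Likewise $gS'\subseteq N$. Conversely, no prime of $\Sigma$ contains both $f$ and $g$. Hence
$$S'=\{\xi\in\cP\mid f\xi\in N\mbox{ and }g\xi\in N\}.$$
The images of $f$ and $g$ in $k[T]$ are nonzero and coprime, so $H_j(f,g;k[T])=0$ for $j=1,2$. By Lemma \ref{chain}, $H_j(f,g;\cP)=0$ for $j=1,2$ as well. It follows that the sequence
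$$0\to S'\to N\oplus N\to fN+gN\to 0,$$
with maps $\xi\mapsto(f\xi,g\xi)$ and $(\alpha,\beta)\mapsto g\alpha-f\beta$, is exact. In particular, $S'$ is a finitely generated graded module.

Put $N''=fN+gN$. This is a graded submodule of $S$, so it has at most $s$ layers. It is generated in bounded degrees, and $\lambda(N''/TN'')\leq 2\lambda(N/TN)$. By Lemma \ref{koszul}, $H_1(T;N'')$ has bounded length. Hence so has the middle term of the exact sequence
$$H_1(T;N'')\to S'/TS'\to(N/TN)^2.$$
Thus $S'$ is generated by a bounded number $\nu$ of elements.

Now apply Lemma \ref{det} to $L\subseteq E'$. It gives $L^{(\nu)}=\bigcup_jL^{(j)}=E$. So $S$ is generated in degrees at most $\nu+1$. By Lemma \ref{numbers}, $S/TS$ has bounded length, and Lemma \ref{koszul} applies to $S$. \fin

\begin{theorem}\label{main}
Assume one of the conditions $(a)$, $(b)$, $(c)$ of Theorem \ref{A}. Then $\rt(I;M)$, $\reg G$, $d-\depth G$ and $\sum_{i\geq 2}i|h_i|$ are bounded.
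\end{theorem}

\pf Passing to $A[X]_{\m A[X]}$ preserves the hypotheses and all the invariants. So we may assume that $k$ is infinite. By Lemma \ref{compare}, it is enough to treat case $(a)$.

By (\ref{seq1}), $H_i(T;G^0)=0$ for $i>0$, while $H_0(T;G^0)$ has length $e_0$ and lies in degrees $0$ and $1$. Combining this with (\ref{seq2}) and Proposition \ref{sally}, we find a bounded integer $b$ such that
\begin{equation}\label{bound}
H_i(T;G)_j=0\ \mbox{ for }j>b,\qquad \sum_i\lambda(H_i(T;G))\leq e_0+b.
\end{equation}
Since $H_i(T;G)_j=0$ for $j<i$, we have $H_i(T;G)=0$ for $i>b$. As $G/TG$ has finite length, this means that $\depth G\geq d-b$.

Because $J$ is a reduction, the local cohomology of $G$ with respect to $\G(I)_+$ is its local cohomology with respect to $(T)$. Hence $\reg G=\max\{j-i\mid H_i(T;G)_j\neq 0\}\leq b$.

The relation type can be computed on $G$ \cite[Remark 2.7]{P2}. Present $G$ as a quotient of $(M/IM)[Y]$, where the variables $Y$ correspond to generators of $I$. The module $(M/IM)[Y]$ has regularity zero, so the kernel has regularity at most $b+1$. Thus $\rt(I;M)\leq b+1$.

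Finally, $z^2p(z)=\sum_{i,j}(-1)^i\lambda(H_i(T;S)_j)z^j$ has only finitely many possible values. By (\ref{hpoly}), the same is true of $(h_2,h_3,\ldots)$. \fin

This proves Theorem \ref{A}.

\medskip

\noindent{\em Proof of Corollary \ref{B}}. $(i)$ We may assume that $k$ is infinite. The initial forms of $x_1,\ldots,x_d$ extend to a basis of $\m/\m^2$ by adding at most $e-1$ elements. The Betti table of $\G(\m)$ over ${\rm Sym}(\m/\m^2)$ is given by the Koszul homology of this basis. Each added element at most doubles the total length of the Koszul homology, and raises its top degree by at most one. So the assertion follows from (\ref{bound}). In dimension zero $T$ is empty, and (\ref{bound}) holds with $b=e$.

$(ii)$ The equality is trivial away from $\m$, so we may localize and assume $M\neq N$. Theorem \ref{A} gives an integer $r\geq e$, depending only on $e$, with $\rt(I;M/N)\leq r$. (If $M/N$ has dimension zero, then $I^e(M/N)=0$ and the relation type is at most $e$.) As in \cite[Theorem 2]{P2}, the module $\oplus_n(I^nM\cap N)t^n$ is the image in $\R(I;M)$ of the kernel of ${\rm Sym}(I)\otimes M\to\R(I;M/N)$. It is therefore generated in degrees at most $r$. \fin

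\section{Some examples}

In this section $Q=k[x_1,\ldots,x_d]$ is a polynomial ring. Each example is a finite free $Q$-algebra $R$ with $R_{\rm red}=Q$. Then $A=R\otimes_QQ_{(x_1,\ldots,x_d)}$ is a Cohen--Macaulay local ring of dimension $d$. The $x_i$ generate a reduction of its maximal ideal $\m$, so $e_0(\m)$ is the rank of $R$. The first construction extends an example of Wang (see \cite{RV3}).

\begin{proposition}\label{stillman}
Let $\fa\subset Q$ be generated by forms $f_1,\ldots,f_n$ of positive degrees $d_1,\ldots,d_n$. There is a Cohen--Macaulay local ring of dimension $d$ and multiplicity $2+\sum(d_i+1)$ whose tangent cone is a finite $Q$-module having $(Q/\fa)(-1)$ as a direct summand.
\end{proposition}

\pf Consider the standard graded ring
$$\widetilde R=Q[y_1,\ldots,y_n,z]/(z^2,\ zy_i,\ y_i^{d_i+3},\ y_iy_j\mbox{ for }i\neq j).$$
The elements $\rho_i=y_i^{d_i+2}-f_iz$ are killed by $z$ and by all the $y_j$. So the ideal that they generate is $\sum Q\rho_i$. The quotient $R$ is free over $Q$, with basis $1$, $z$ and the $y_i^j$ for $1\leq j\leq d_i+1$.

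Take a nonzero element $\sum a_i\rho_i$ with $a_i\in Q$, and let $m=\min_i({\rm ord}(a_i)+d_i)$. Let $a_i'$ and $a_i''$ be the components of $a_i$ of degrees $m-d_i$ and $m-d_i+1$. If $\sum a_i'f_i\neq 0$, the initial form of the element is $-(\sum a_i'f_i)z$. Otherwise it is $\sum a_i'y_i^{d_i+2}-(\sum a_i''f_i)z$. Hence
$$\G(\m)=\widetilde R/(\fa z\oplus Z),\qquad Z=\Big\{\sum a_iy_i^{d_i+2}\ \Big|\ a_i\in Q,\ \sum a_if_i=0\Big\},$$
and $Qz/\fa z$ is a direct summand. \fin

\begin{remark}{\rm
In this example ${\rm pd}_Q(Q/\fa)\leq d-\depth\G(\m)$. So case $(b)$ of Theorem \ref{A} implies Stillman's conjecture. Moreover, $\rt(\m)$ is at least the largest degree of a minimal generator of the syzygy module $Z$. Take for $\fa$ the homogeneous Mayr--Meyer ideals of \cite{BS}. They show that any bound for $\rt(\m)$ in terms of $e_0$ grows at least doubly exponentially. This is in contrast with Theorem \ref{C}.
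}\end{remark}

The multiplicity in Proposition \ref{stillman} exceeds the embedding codimension by an amount that grows with the degrees $d_i$. To avoid this, we produce forms of high degree from powers of a linear operator. From now on $k$ has characteristic zero. Let $X_1,\ldots,X_d$ be new variables, let $\partial_i$ denote differentiation with respect to the $i$-th variable, and let $\delta=\sum x_i\,\partial/\partial X_i$ act on $Q\otimes k[X]$.

\begin{lemma}\label{polar}
Let $f\in Q$ be a form of degree $j\geq 1$. There are $u\in Q_1\otimes k[X]_j$ and $u'\in Q_1\otimes k[X]_{j-1}$ such that $\delta^{j-1}u=fX_1$ and $\delta^{j-1}u'=f$.
\end{lemma}

\pf If $\varphi\in k[X]$ is a form of degree $m\geq 1$, Taylor's formula gives
$$\delta^m\varphi=m!\,\varphi(x),\qquad\delta^{m-1}\varphi=(m-1)!\sum_l(\partial_l\varphi)(x)X_l.$$
Put $F=x_1f$, and define $u$ and $u'$ by
$$j!\,u=\sum_ix_i(\partial_iF)(X)-jx_1f(X),\qquad j!\,u'=\sum_ix_i(\partial_if)(X).$$
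By Euler's identity, $\delta^{j-1}u=\sum_l(\partial_lF-x_1\partial_lf)X_l=fX_1$ and $\delta^{j-1}u'=f$. \fin

\begin{theorem}\label{depthzero}
For every $d\geq 2$ there is a $d$-dimensional Cohen--Macaulay local ring $(A,\m)$ with $\varepsilon(\m)=2$ and $\depth\G(\m)=0$.
\end{theorem}

\pf We start from a three-generated ideal with quotient of depth zero, a variant of those in \cite{Mc}. Put $\tau=x_1^{d-1}x_2^{d+2}$ and $\mu_i=x_1^{i-3}x_2^{d-i}$ for $3\leq i\leq d$, and let
$$a=x_1^d,\qquad b=x_2^{d+3},\qquad c=\sum_{i=3}^d\frac{\tau}{\mu_i}\,x_i^{d-2}.$$
The form $c$ has degree $2d+2$; it is zero if $d=2$. Among the monomials in $x_1,x_2$ of degree $2d+1$, only $\tau$ lies outside $(a,b)$. So $\mu_ic\equiv\tau x_i^{d-2}$ modulo $(a,b)$. Also $x_1\tau,x_2\tau\in(a,b)$, while $\tau\notin(a,b,x_3,\ldots,x_d)$. Hence the class of $\tau$ in $Q/(a,b,c)$ is nonzero and is killed by a power of $(x_1,\ldots,x_d)$.

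\smallskip
{\em The ring.} Let $V\subset k[X]$ be the space of polynomials of degree at most $2d+2$, and denote the constant polynomial $1\in V$ by $\omega$. The space $V$ is a module over $D=k[\partial_1,\ldots,\partial_d]/(\partial_1,\ldots,\partial_d)^{2d+3}$. Let $U=D\oplus V$ be the trivial extension, in which $V^2=0$. Put $C=Q\otimes U$, graded by the degree in $x$ only. We regard $\delta=\sum x_i\otimes\partial_i$ as an element of $C_1$; it satisfies $\delta^{2d+3}=0$. Make $C$ a graded algebra over $P=Q[y]$ by $y\mapsto\delta$.

Apply Lemma \ref{polar} to $a^2$. Apply it also to $ab/x_1$ and to $c$, and multiply the results by $x_1$. We obtain $u_1\in Q_1\otimes k[X]_{2d}$ and $u_2\in Q_2\otimes V$ such that
$$\delta^{2d-1}u_1=a^2X_1,\qquad\delta^{2d+1}u_2=abX_1+x_1c\,\omega.$$
Put $u=u_1+u_2$, so that $u^2=0$. Let $\widetilde R=P\oplus Cv$ be the commutative $P$-algebra with product
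$$(\alpha v)(\beta v)=\alpha\beta(\delta^2-u)v\qquad(\alpha,\beta\in C).$$
Since $(\delta^2+u)(\delta^2-u)=\delta^4$, the element
$$\rho=y^4-(\delta^2+u)v$$
kills $Cv$. So the ideal generated by $\rho$ is $P\rho$, and
$$R=\widetilde R/P\rho=Q\oplus Qy\oplus Qy^2\oplus Qy^3\oplus Cv$$
is free over $Q$ of rank $4+\dim_kU$. The ideal $Cv$ is nilpotent because $\delta^2-u$ is nilpotent. Thus $R_{\rm red}=Q$. Let $A$ be the corresponding local ring.

Grade the $P$-module $\widetilde R$ by giving $v$ degree one. Since $\delta^2-u$ has no term of degree zero, the $i$-th power of the maximal ideal $\widetilde R_{\geq 1}$ is $\widetilde R_{\geq i}$. As $\rho\in\widetilde R_{\geq 2}$, the embedding dimension of $A$ is $d+1+\dim_kU=e_0+d-3$. In other words, $\varepsilon(\m)=2$.

\smallskip
{\em The tangent cone.} As a $P$-module, $\G(\m)$ is the quotient of $\widetilde R$ by the initial forms of the elements of $P\rho$. Let $q=q_j+q_{j+1}+\cdots\in P$, with $q_j\neq 0$. The components of $q\rho$ in degrees $j+2$ and $j+3$ are
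$$-q_ju_1v\quad\mbox{and}\quad-\big(q_{j+1}u_1+q_j(\delta^2+u_2)\big)v.$$
The component in degree $j+4$ contains the term $q_jy^4$, so it does not lie in $Cv$. Consequently the kernel of $Cv\to\G(\m)$ is $Kv$, where
$$K=Pu_1+(0:_Pu_1)(\delta^2+u_2).$$

For $0\leq i\leq 2d$, the element $\delta^iu_1$ is nonzero and homogeneous of degree $2d-i$ in $X$. So these elements are linearly independent over $Q$, and $(0:_Pu_1)=(y^{2d+1})$. Therefore $K$ is generated over $Q$ by the $\delta^iu_1$ with $i\leq 2d-2$, together with
$$a^2X_1,\qquad x_1a^2\omega,\qquad abX_1+x_1c\,\omega,\qquad x_1ab\,\omega.$$
Consider a $Q$-linear combination of these generators that lies in $Q\omega$. It does not involve the $\delta^iu_1$ with $i\leq 2d-2$. Since $a$ and $b$ are coprime, the pair of coefficients of $a^2X_1$ and $abX_1+x_1c\,\omega$ is a multiple of $(-b,a)$. It follows that
$$K\cap Q\omega=x_1a\,(a,b,c)\,\omega.$$
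So the class of $x_1a\tau\omega v$ in $\G(\m)$ is nonzero and is killed by a power of $(x_1,\ldots,x_d)$. As $\G(\m)$ is finite over $Q$, it has depth zero. This proves the theorem, and with it Theorem \ref{D}. \fin

\end{document}
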